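\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bF}{\mathbb{F}}

\begin{document}

\title[Nilpotent branched covers and expanding surfaces]{Nilpotent branched covers, expanding surfaces,\\ and a question of Manning and Ruffoni}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed, negatively curved $3$--pseudomanifolds whose fundamental groups have Kazhdan's property (T), settling a question of Manning and Ruffoni. The examples are covers of the $3$--sphere branched over the edges of a tetrahedron, with nilpotent deck groups of prime exponent.
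\end{abstract}

\maketitle

\section{Introduction}

We begin with a broad question.

\begin{question}\label{q:broad}
How much of the theory of hyperbolic $3$--manifold groups remains true if the manifold is allowed finitely many singular points?
\end{question}

A \emph{closed $3$--pseudomanifold} is a finite connected simplicial complex in which the link of each vertex is a closed connected orientable surface. Such a space is the \emph{cone-off} of a compact $3$--manifold, obtained by attaching a cone to each boundary component. It is \emph{negatively curved} if it carries a locally CAT$(-1)$ metric, in which case it is aspherical and its fundamental group is hyperbolic.

When there are no singular points, the fundamental group has many actions on cube complexes. Closed hyperbolic $3$--manifold groups are cubulated \cite{KM12,BW12} and virtually special \cite{Ago13}. Property (T) is the opposite extreme, since it forces every action on a finite-dimensional CAT$(0)$ cube complex to have a fixed point \cite{NR97}. By a theorem of Fujiwara \cite{Fuj99} and geometrization, no infinite fundamental group of a compact $3$--manifold has property (T).

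The standard singular examples come from right-angled Coxeter groups and from strict hyperbolization, and these are cubulated too (see \cite{LR24} for the latter). Their Gromov boundary is the \emph{Pontryagin sphere}, an inverse limit of closed orientable surfaces of growing genus. Manning and Ruffoni recently found examples which are not cubulated.

\begin{theorem}[{\cite[Theorem 1.3]{MR26}}]\label{thm:MR}
There are compact hyperbolic $3$--manifolds with totally geodesic boundary whose cone-offs are negatively curved, and have fundamental groups containing an infinite quasiconvex subgroup with property (T).
\end{theorem}

They start from the triangle complexes of Lubotzky, Manning and Wilton \cite{LMW19}, thicken them, and close up the result using mirrors. The resulting groups split over surface subgroups, so they do not themselves have property (T). This led them to the following problem \cite[Question 6.5]{MR26}.

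\begin{question}\label{q:MR}
Is there a closed $3$--pseudomanifold which is negatively curved, or at least aspherical, and whose fundamental group has property (T)?
\end{question}

We show that the answer is \emph{yes}, with negative curvature. The examples are easy to describe. The complement in $S^3$ of the $1$--skeleton of a tetrahedron has fundamental group a free group $F$ of rank three. Given an integer $c\geq 1$ and an odd prime $p>c$, let
\[ P(c,p)\longrightarrow S^3 \]
be the regular branched cover whose deck group is the largest quotient of $F$ of exponent $p$ and nilpotency class at most $c$. View $S^3$ as the double of the tetrahedron. Then $P(c,p)$ is a triangulated closed orientable $3$--pseudomanifold, with $2p$ tetrahedra around each edge. All its vertex links are isomorphic to a single triangulated surface $\Sigma(c,p)$.

Our strategy is that of \cite{LMW19}. One chooses the finite local groups so that the links have no short cycles, which gives negative curvature, and are good expanders, which gives property (T). The two conditions are made precise in Definitions \ref{def:large} and \ref{def:lambda}. Known criteria then give the following.

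\begin{theorem}\label{thm:criterion}
There is a constant $k_0\geq 7$ for which the following hold, for all $P=P(c,p)$ and $\Sigma=\Sigma(c,p)$.
\begin{enumerate}
\item If $\Sigma$ is $7$--large, then $P$ is aspherical, and $\pi_1P$ is hyperbolic with boundary the Pontryagin sphere.
\item If $\Sigma$ is $k_0$--large, then $P$ is negatively curved.
\item If $\lambda_1(\Sigma)>\frac12$, then $\pi_1P$ has property (T).
\end{enumerate}
\end{theorem}

The difficulty is to meet both conditions when the links are \emph{surfaces}. The links in \cite{LMW19} are bipartite Ramanujan graphs. One can turn such a graph into a triangulated surface by coning off suitable cycles, but its girth gives no control over loops through the new vertices. In Section \ref{sec:surfaces} we show that nilpotent groups give the required control.

\begin{proposition}\label{prop:surfaces}
Let $c\geq 1$, let $p>c$ be an odd prime, and set
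\[ \varepsilon(c,p)=2p^{-1/2^{c-1}}. \]
\begin{enumerate}
\item\label{it:large} If $k\geq 4$ and $c\geq 2k-2$, then $\Sigma(c,p)$ is $k$--large.
\item\label{it:gap} $\lambda_1(\Sigma(c,p))\geq 1-\varepsilon(c,p)$.
\end{enumerate}
\end{proposition}

The class required in \eqref{it:large} does not depend on $p$. We may therefore fix $c$ first and let $p$ grow afterwards.

\begin{corollary}\label{cor:yes}
Let $c\geq 2k_0-2$ and let $p>2^{2^c}$ be prime. Then $P(c,p)$ is a closed, orientable, negatively curved $3$--pseudomanifold. Its fundamental group is hyperbolic, has the Pontryagin sphere as its boundary, and has property (T). Moreover $P(c,p)$ is the cone-off of a compact hyperbolic $3$--manifold with totally geodesic boundary.
\end{corollary}
\begin{proof}
The bound on $p$ gives $\varepsilon(c,p)<\frac12$. By Proposition \ref{prop:surfaces}, all three parts of Theorem \ref{thm:criterion} apply. The remaining assertions are in Lemma \ref{lem:pseudo} below.
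\end{proof}

If one asks only for an aspherical example with hyperbolic fundamental group, then $c=12$ and any prime $p>2^{4096}$ will do. Larger primes give stronger fixed point properties.

\begin{theorem}\label{thm:more}
Fix $c\geq 2k_0-2$ and $q\in[2,\infty)$. For all sufficiently large primes $p$, the group $\Gamma=\pi_1P(c,p)$ satisfies the following.
\begin{enumerate}
\item\label{it:Lq} Every affine isometric action of $\Gamma$ on an $L^q$--space has a fixed point.
\item\label{it:confdim} The conformal dimension of $\partial\Gamma$ is at least $q$.
\item\label{it:covers} $\Gamma$ has finite quotients of arbitrarily large order.
\end{enumerate}
In particular, the groups of Corollary \ref{cor:yes} fall into infinitely many quasi-isometry classes.
\end{theorem}

Without property (T), infinitely many quasi-isometry classes with Pontryagin sphere boundary were found among Coxeter groups in \cite{FGLS}.

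Several of our ingredients have appeared elsewhere. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06} built negatively curved pseudomanifolds from simplices of finite groups with many retractions. The use of nilpotent local groups to prove property (T) is due to Ershov and Jaikin-Zapirain \cite{EJ10}. Caprace, Conder, Kaluba and Witzel \cite{CCKW22} combined it with the ideas of \cite{LMW19} to obtain hyperbolic groups acting on $2$--complexes. The main new step here is Proposition \ref{prop:surfaces}\eqref{it:large}.

We leave the following open (compare \cite[Questions 6.1 and 6.3]{MR26} and Remark \ref{rem:tori}).

\begin{question}
Are the groups of Corollary \ref{cor:yes} residually finite? Is there a negatively curved example with property (T) in which every link is a sphere or a torus?
\end{question}

\subsection{Conventions}
Throughout, $c$ is a positive integer and $p>c$ is an odd prime. The lower central series of a group $F$ is $F=\gamma_1F\geq\gamma_2F\geq\cdots$, and $F^p$ is the subgroup generated by all $p$th powers. Conformal dimension means Ahlfors regular conformal dimension.

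\section{Tetrahedral pseudomanifolds}\label{sec:tetra}

We first recall a classical picture. For $p\geq5$ there is a regular truncated hyperbolic tetrahedron whose hexagonal faces meet one another at angle $\pi/p$, and meet the four truncation triangles at right angles. The reflections in the hexagonal faces generate the Kleinian group
\[ \langle r_0,r_1,r_2,r_3 \mid r_i^2=(r_ir_j)^p=1\rangle . \]
Any three of them generate an infinite triangle group. We will replace these triangle groups by finite quotients, so that the missing vertices can be put back. It is convenient to define the groups and complexes in all dimensions at once.

\begin{definition}[The groups]
For a nonempty finite set $I$, let
\[ W_I=\langle r_i\ (i\in I)\mid r_i^2=1\rangle, \]
and let $F_I$ be the subgroup of elements of even length. For any $a\in I$, the group $F_I$ is free on the elements $r_ar_i$ with $i\neq a$. Set
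\[ N_I=(\gamma_{c+1}F_I)\,F_I^p,\qquad G_I=W_I/N_I,\qquad Q_I=F_I/N_I . \]
We call the elements of $Q_I$ \emph{even}, and we put $G_\varnothing=1$.
\end{definition}

The group $Q_I$ is finitely generated and nilpotent, and has exponent dividing $p$, so it is a finite $p$--group. It has index two in $G_I$. If $|I|=2$, then $G_I$ is dihedral of order $2p$.

Since $N_I$ is a verbal subgroup of $F_I$, every map of sets $\phi\colon J\to I$ induces a homomorphism $G_J\to G_I$ with $r_j\mapsto r_{\phi(j)}$. In particular, for $J\subseteq I$ the group $G_J$ is a retract of $G_I$, and we regard it as a subgroup.

\begin{lemma}\label{lem:intersection}
For $J,J'\subseteq I$ we have $G_J\cap G_{J'}=G_{J\cap J'}$.
\end{lemma}
\begin{proof}
We may assume that $J$ and $J'$ are nonempty. Let $g\in G_J\cap G_{J'}$.

Suppose first that there is some $j\in J\cap J'$. Consider the map $I\to I$ which fixes $J$ pointwise and sends everything else to $j$. The induced endomorphism fixes $g$ and carries $G_{J'}$ into $G_{J\cap J'}$. Hence $g\in G_{J\cap J'}$.

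If $J$ and $J'$ are disjoint, choose $j\in J$ and $j'\in J'$. The map fixing $J$ and sending everything else to $j'$ shows that $g\in\langle r_{j'}\rangle$. By symmetry $g\in\langle r_j\rangle$. Since $r_j\neq r_{j'}$ in the dihedral group $G_{\{j,j'\}}$, we get $g=1$.
\end{proof}

\begin{definition}[The complexes]
Let $\Delta$ be the simplex with vertex set $I$. The complex $X_I$ is made from one copy $g\Delta$ of $\Delta$ for each $g\in G_I$, by gluing $g\Delta$ to $gr_i\Delta$ along the face opposite $i$, using the identity map. Each vertex of $X_I$ has a \emph{type} in $I$. We set
\[ \Sigma(c,p)=X_{\{1,2,3\}},\qquad P(c,p)=X_{\{0,1,2,3\}} . \]
\end{definition}

The simplices of $X_I$ whose set of types is $S$ correspond to the left cosets of $G_{I\smallsetminus S}$. Explicitly, a simplex corresponds to the set of those $g$ for which $g\Delta$ contains it. By Lemma \ref{lem:intersection}, the coset of a simplex is the intersection of the cosets of its vertices. So a simplex is determined by its vertices, and $X_I$ is a simplicial complex. The same description shows that the link of a simplex of type $S$ is isomorphic to $X_{I\smallsetminus S}$. The group $G_I$ acts on $X_I$ on the left, simply transitively on the top-dimensional simplices.

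\begin{lemma}\label{lem:pseudo}
The complex $\Sigma=\Sigma(c,p)$ is a closed connected orientable surface in which each vertex has degree $2p$. The complex $P=P(c,p)$ is a closed orientable $3$--pseudomanifold with all vertex links isomorphic to $\Sigma$, and it is the branched cover described in the introduction. If $p\geq 5$, then $P$ is the cone-off of a compact hyperbolic $3$--manifold with totally geodesic boundary.
\end{lemma}
\begin{proof}
If $|J|=2$ then $X_J$ is a cycle of length $2p$, so $\Sigma$ is a closed surface with the stated degrees. Both $\Sigma$ and $P$ are connected, because the $r_i$ generate. Adjacent top-dimensional simplices are indexed by elements of opposite parity, and orienting them according to parity orients $\Sigma$ and $P$.

Now let $I=\{0,1,2,3\}$. The group $Q_I$ acts freely on $P$ away from the $1$--skeleton, and the quotient is the double of $\Delta$. In this double, the complement of the $1$--skeleton retracts to the dual graph. That graph has two vertices and four edges, and its fundamental group is $F_I$. By construction, the cover in question corresponds to $N_I$.

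Finally, replace each tetrahedron of $P$ by the truncated tetrahedron described above. The angles around each edge sum to $2p\cdot\pi/p=2\pi$. We obtain a hyperbolic manifold in which the truncation triangles form a totally geodesic boundary, and its cone-off is $P$.
\end{proof}

\subsection{Geometric conditions on the links}

\begin{definition}[\cite{JS06}]\label{def:large}
Let $k\geq4$. A simplicial complex is \emph{$k$--large} if it is flag and its $1$--skeleton has no induced cycle of length $m$ with $4\leq m<k$. It is \emph{locally $k$--large} if the link of every nonempty simplex is $k$--large.
\end{definition}

\begin{definition}\label{def:lambda}
Suppose that a finite complex $L$ has connected, $d$--regular $1$--skeleton, with adjacency matrix $M$. We write $\lambda_1(L)$ for the least nonzero eigenvalue of $1-M/d$.
\end{definition}

\section{Curvature and property (T)}\label{sec:criteria}

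This section proves Theorem \ref{thm:criterion}. For surfaces, largeness plays the role that girth plays for graphs. We use the following results.

\begin{theorem}[{\cite[Theorems 2.1, 4.1 and 14.1]{JS06}}]\label{thm:JS}
Let $X$ be a finite connected simplicial complex.
\begin{enumerate}
\item If $X$ is locally $7$--large, then $X$ is aspherical and $\pi_1X$ is hyperbolic.
\item For each finite set $\Pi$ of hyperbolic simplices there is a number $k$, depending only on $\Pi$, with the following property. If $X$ is locally $k$--large and has a piecewise hyperbolic metric with all simplices isometric to members of $\Pi$, then $X$ is locally CAT$(-1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Zaw10}}]\label{thm:Zaw}
If $X$ is a locally $7$--large, closed, orientable $3$--pseudomanifold, then the Gromov boundary of $\pi_1X$ is the Pontryagin sphere.
\end{theorem}

For property (T) we use the spectral criterion of \.Zuk \cite{Zuk96} and Ballmann--\'Swi\k{a}tkowski \cite{BS97}. An account is given in \cite[Section 5.5]{BHV08}.

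\begin{theorem}\label{thm:Zuk}
Let $Z$ be a finite connected simplicial $2$--complex in which the link $L$ of every vertex is a connected graph with $\lambda_1(L)>\frac12$. Then $\pi_1Z$ has property (T).
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
In a flag complex, links are full subcomplexes. So if $\Sigma$ is $k$--large then so are its links, and $P$ is locally $k$--large. Part (1) now follows from Theorems \ref{thm:JS}(1) and \ref{thm:Zaw}.

For (2), make every tetrahedron of $P$ a regular hyperbolic tetrahedron with edges of length one. This shape does not depend on $c$ or $p$, so Theorem \ref{thm:JS}(2) provides an absolute constant $k_0$. We may assume $k_0\geq7$.

For (3), let $Z$ be the $2$--skeleton of $P$. Then $\pi_1Z=\pi_1P$, and the link of each vertex in $Z$ is the $1$--skeleton of $\Sigma$. Apply Theorem \ref{thm:Zuk}.
\end{proof}

Only the vertex links are required to expand. This matters, because the edge links of $P$ are long cycles, which are very poor expanders.

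\section{Finding expanding surfaces}\label{sec:surfaces}

We now prove Proposition \ref{prop:surfaces}. In this section $I=\{1,2,3\}$, $Q=Q_I$ and $\Sigma=\Sigma(c,p)$. For $i\in I$ we write $C_i=Q_{I\smallsetminus\{i\}}$. This is the cyclic group of order $p$ consisting of the rotations about the vertex of type $i$ of the base triangle. Any two of $C_1,C_2,C_3$ generate $Q$.

\subsection{The setup}
To show that a word is nontrivial in $Q$ we use a variant of the Magnus expansion \cite{Mag35}. Let $A$ be the quotient of the free associative algebra $\bF_p\langle\xi_1,\xi_2,\xi_3\rangle$ by the ideal generated by the squares $\xi_i^2$ and the monomials of length greater than $c$. Call a monomial \emph{reduced} if no two consecutive letters are equal. The reduced monomials of length at most $c$ form a basis of $A$.

Let $A^+$ be the ideal generated by the $\xi_i$. Since $(A^+)^{c+1}=0$, the group $1+A^+$ is nilpotent of class at most $c$. Since $p>c$, we have $(1+x)^p=1+x^p=1$ for all $x\in A^+$.

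Put $u_i=1+\xi_i$, so that $u_i^{-1}=1-\xi_i$. Sending the free generators $r_1r_i$ of $F_I$ to $u_1^{-1}u_i$ therefore defines a homomorphism $\mu\colon Q\to 1+A^+$. As $r_ar_b=(r_1r_a)^{-1}(r_1r_b)$, it satisfies
\begin{equation}\label{eq:mu}
\mu(r_ar_b)=(1-\xi_a)(1+\xi_b)\qquad\text{for all }a,b\in I .
\end{equation}

\begin{lemma}\label{lem:coeff}
Suppose $c\geq2$, $a\neq b$ and $0\leq t<p$. The element $\mu((r_ar_b)^t)$ involves only the letters $\xi_a$ and $\xi_b$. In it, the coefficient of $\xi_a$ is $-t$, and the coefficient of $\xi_a\xi_b$ is $-t(t+1)/2$.
\end{lemma}
\begin{proof}
By \eqref{eq:mu} the element is $(1+x)^t$, where $x=\xi_b-\xi_a-\xi_a\xi_b$. Modulo monomials of length at least three, it equals
\[ 1+t(\xi_b-\xi_a-\xi_a\xi_b)-\binom t2(\xi_a\xi_b+\xi_b\xi_a). \qedhere\]
\end{proof}

\subsection{Excluding short cycles}
Consider a closed edge path $v_1,\ldots,v_m$ in $\Sigma$, with indices taken modulo $m$. Call it \emph{taut} if, for every $s$, the vertices $v_{s-1},v_s,v_{s+1}$ are distinct and do not span a triangle of $\Sigma$.

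\begin{proposition}\label{prop:taut}
Every taut closed edge path in $\Sigma$ has length greater than $c/2$.
\end{proposition}
\begin{proof}
Suppose that $v_1,\ldots,v_m$ is taut and $2m\leq c$. Let $i_s$ be the type of $v_s$, so $i_s\neq i_{s+1}$. The edge $v_sv_{s+1}$ corresponds to a coset with two elements, exactly one of which is even. Call that element $h_s$. Both $h_{s-1}$ and $h_s$ lie in the coset of $v_s$, so
\begin{equation}\label{eq:relation}
g_s:=h_{s-1}^{-1}h_s\in C_{i_s}\qquad\text{and}\qquad g_1g_2\cdots g_m=1 .
\end{equation}
By Lemma \ref{lem:coeff}, the letter $\xi_{i_s}$ does not occur in $\mu(g_s)$.

For each $s$ we choose a monomial $B_s$ with nonzero coefficient in $\mu(g_s)$. Let $a=i_{s-1}$, let $b$ be the element of $I$ other than $a$ and $i_s$, and write $g_s=(r_ar_b)^t$ with $0\leq t<p$. The edge $v_{s-1}v_s$ is the coset $h_{s-1}\langle r_b\rangle$. There are two cases.
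\begin{itemize}
\item Suppose $i_{s+1}=a$. Then the edge $v_sv_{s+1}$ is $h_s\langle r_b\rangle$. The two edges are distinct, so $t\neq0$. Take $B_s=\xi_a$.
\item Suppose $i_{s+1}=b$. Then the edge $v_sv_{s+1}$ is $h_s\langle r_a\rangle$. The two edges lie in no common triangle, so their cosets are disjoint. Hence $g_s$ is neither $1$ nor $r_br_a$, that is, $t\not\equiv0,-1\pmod p$. Take $B_s=\xi_a\xi_b$.
\end{itemize}
In both cases Lemma \ref{lem:coeff} shows that $B_s$ has nonzero coefficient in $\mu(g_s)$. Also, in both cases, $B_s$ begins with $\xi_{i_{s-1}}$ and ends with $\xi_{i_{s+1}}$.

Now let $B=B_1B_2\cdots B_m$. The last letter of $B_s$ is $\xi_{i_{s+1}}$ and the first letter of $B_{s+1}$ is $\xi_{i_s}$. These are different, so $B$ is reduced. Its length is positive and at most $2m\leq c$, so it is a basis element of $A$ other than $1$. Observe that
\begin{equation}\label{eq:flank}
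\text{any letter of $B$ immediately before or after the block $B_s$ is $\xi_{i_s}$.}
\end{equation}

The coefficient of $B$ in $\mu(g_1)\cdots\mu(g_m)$ is a sum over the factorizations $B=B_1'\cdots B_m'$ into possibly empty monomials. Each factorization contributes the product over $s$ of the coefficient of $B_s'$ in $\mu(g_s)$. If this product is nonzero, then $B_s'$ avoids $\xi_{i_s}$ for every $s$. We claim that this forces $B_s'=B_s$ for every $s$.

We show by induction on $s<m$ that $|B_1'\cdots B_s'|\leq|B_1\cdots B_s|$, the case $s=0$ being trivial. If the inequality holds for $s-1$ and fails for $s$, then $B_s'$ contains the letter of $B$ immediately after $B_s$. This contradicts \eqref{eq:flank}. The same induction, starting from the right-hand end, gives $|B_{s+1}'\cdots B_m'|\leq|B_{s+1}\cdots B_m|$. The total lengths agree, so all these inequalities are equalities. This proves the claim.

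Thus exactly one factorization contributes, and $B$ has nonzero coefficient in $\mu(g_1\cdots g_m)$. This contradicts \eqref{eq:relation}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surfaces}\eqref{it:large}]
Adjacent vertices have different types, so no four vertices of $\Sigma$ are pairwise adjacent. Suppose $\Sigma$ is not $k$--large. Then it contains either a $3$--cycle which does not span a triangle, or an induced cycle of length between $4$ and $k-1$. Either is a taut closed path of length at most $k-1\leq c/2$, contrary to Proposition \ref{prop:taut}.
\end{proof}

\subsection{Expansion}
The next lemma is not new. The tensor square argument which proves it goes back to \cite{EJ10} for class two, and was extended to higher class in \cite{EJK17,ER18}. We include the short proof of the version we need.

\begin{lemma}\label{lem:angle}
Let $H$ be a finite $p$--group of class at most $c$, generated by subgroups $Y$ and $Y'$. Let $V$ be a finite-dimensional unitary representation of $H$ with no nonzero invariant vector. If $v$ is fixed by $Y$ and $v'$ is fixed by $Y'$, then
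\[ |\langle v,v'\rangle|\leq\varepsilon(c,p)\,\|v\|\,\|v'\| . \]
\end{lemma}
\begin{proof}
We use induction on $c$. By decomposing $V$ and applying the Cauchy--Schwarz inequality, we may assume that $V$ is irreducible and nontrivial. If $\dim V=1$, then one of $Y,Y'$ acts nontrivially, so one of $v,v'$ is zero. This includes the case $c=1$.

Otherwise $c\geq2$, and $d=\dim V$ is at least $p$, since it divides $|H|$. We may assume that $v$ and $v'$ are unit vectors. Let $H$ act by conjugation on $\mathrm{End}(V)$, with the Hilbert--Schmidt inner product. Write the orthogonal projections onto $v$ and $v'$ as
\[ \tfrac1d\,\mathrm{Id}+w\qquad\text{and}\qquad\tfrac1d\,\mathrm{Id}+w' . \]
Then $w$ and $w'$ are traceless, have norm at most one, and are fixed by $Y$ and $Y'$ respectively. By Schur's lemma, the centre $Z(H)$ acts trivially on the space of traceless endomorphisms, and this space has no nonzero invariant vector. The inductive hypothesis for $H/Z(H)$ gives
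\[ |\langle v,v'\rangle|^2=\frac1d+\langle w,w'\rangle\leq\frac1p+2p^{-1/2^{c-2}}\leq 3p^{-1/2^{c-2}}\leq\varepsilon(c,p)^2 . \qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surfaces}\eqref{it:gap}]
The vertices of type $i$ are identified with $Q/C_i$. So a real function $f$ on the vertices of $\Sigma$ is the same as a triple $(f_1,f_2,f_3)$, where $f_i\in\ell^2(Q)$ is invariant under right translation by $C_i$. With counting measures, $\|f\|^2=\frac1p\sum_i\|f_i\|^2$.

Each edge lies in exactly one even triangle. Hence the edges joining types $i$ and $j$ are the pairs $\{gC_i,gC_j\}$, one for each $g\in Q$. The adjacency matrix $M$ therefore satisfies
\[ \langle Mf,f\rangle=\sum_{i\neq j}\langle f_i,f_j\rangle , \]
where the sum is over ordered pairs.

The functions which are constant on each type form an invariant subspace, on which $M/2p$ has eigenvalues $1,-\frac12,-\frac12$. Suppose that $f$ is orthogonal to this subspace. Then each $f_i$ has sum zero. Apply Lemma \ref{lem:angle} to the right regular representation of $Q$ on functions of sum zero. With $\varepsilon=\varepsilon(c,p)$, we obtain
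\[ \langle Mf,f\rangle\leq\varepsilon\sum_{i\neq j}\|f_i\|\,\|f_j\|\leq2\varepsilon\sum_i\|f_i\|^2=2p\,\varepsilon\,\|f\|^2 . \]
So all the remaining eigenvalues of $M/2p$ are at most $\varepsilon$.
\end{proof}

This completes the proof of Proposition \ref{prop:surfaces}, and with it the proof of Corollary \ref{cor:yes}.

\section{Further properties}\label{sec:further}

It remains to prove Theorem \ref{thm:more}. From now on $I=\{0,1,2,3\}$, $P=P(c,p)$ and $\Gamma=\pi_1P$.

\subsection{Fixed points and conformal dimension}
Let $\widehat G$ be the group of all lifts of elements of $G_I$ to the universal cover $\widetilde P$. It acts simply transitively on tetrahedra. Since the vertex links are connected surfaces, any two tetrahedra are joined by a chain in which consecutive members share a face. So $\widehat G$ is generated by the reflections $\hat r_0,\ldots,\hat r_3$ in the faces of one tetrahedron, which we take to be a lift of the base tetrahedron.

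Let $\widehat Q<\widehat G$ be the preimage of $Q_I$. It contains $\Gamma$ with finite index, and is generated by the three subgroups
\[ Y_j=\langle\hat r_0\hat r_j\rangle,\qquad j=1,2,3 . \]
For $i\neq j$, the group $Y_{ij}=\langle Y_i,Y_j\rangle$ fixes a vertex of $\widetilde P$. Since $\Gamma$ acts freely, $Y_{ij}$ maps isomorphically to $Q_{\{0,i,j\}}$. In the language of \cite{LMW19}, this shows that $\widehat Q$ is a quotient of an extended $p$--fold triangle group.

The argument below is an instance of Oppenheim's method of almost commuting projections \cite{Opp17}. The use of $L^q$ fixed point theorems to bound conformal dimension follows Bourdon \cite{Bou12}.

\begin{proof}[Proof of Theorem \ref{thm:more}\eqref{it:Lq} and \eqref{it:confdim}]
Take $p$ so large that Corollary \ref{cor:yes} applies and
\[ \delta:=2\,\varepsilon(c,p)^{2/q}\leq\tfrac1{100}. \]
An affine isometric action of $\Gamma$ on an $L^q$--space induces one of $\widehat Q$ on a finite $\ell^q$--sum of copies of that space. A fixed point of the induced action gives a fixed point for $\Gamma$. So it is enough to consider an action of $\widehat Q$ on an $L^q$--space $V$. Let $E_j$ and $E_{ij}$ be the maps $V\to V$ given by averaging over $Y_j$ and $Y_{ij}$. They are affine and $1$--Lipschitz. We first show that
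\begin{equation}\label{eq:angleLq}
\|E_iE_jv-E_{ij}v\|\leq\delta\,\|v-E_{ij}v\|\qquad\text{for all }v\in V.
\end{equation}

Take $E_{ij}v$ as the origin, so that $Y_{ij}$ acts linearly. Then $E_iE_j-E_{ij}$ is given by an element $T$ of the group ring of $Y_{ij}$. By Lemma \ref{lem:angle}, $T$ has norm at most $\varepsilon(c,p)$ on $\ell^2(Y_{ij})$, and it has norm at most $2$ on $\ell^\infty(Y_{ij})$. By the Riesz--Thorin theorem it has norm at most $\delta$ on $\ell^q(Y_{ij})$, and hence, by Fubini's theorem, on $\ell^q(Y_{ij};V)$. The map $w\mapsto(g^{-1}w)_{g\in Y_{ij}}$ embeds $V$ in $\ell^q(Y_{ij};V)$. It multiplies norms by a constant and intertwines the given action with left translation. This proves \eqref{eq:angleLq}.

Let $D(v)=\max_j\|v-E_jv\|$. Since $\|v-E_iE_jv\|\leq2D(v)$, inequality \eqref{eq:angleLq} gives $\|v-E_{ij}v\|\leq2D(v)/(1-\delta)$. Applying \eqref{eq:angleLq} in both orders, we get
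\[ \|E_iE_jv-E_jE_iv\|\leq\frac{4\delta}{1-\delta}D(v)\leq\frac{D(v)}{24}. \]
The function $D$ is $2$--Lipschitz, so $D(E_jv)\leq3D(v)$. Put $v_1=E_3v$, $v_2=E_2v_1$ and $v_3=E_1v_2$. Then $E_1v_3=v_3$, and
\begin{align*}
\|E_2v_3-v_3\|&=\|E_2E_1v_2-E_1E_2v_2\|\leq\tfrac{9}{24}D(v),\\
\|E_3v_3-v_3\|&\leq\|E_3E_1v_2-E_1E_3v_2\|+\|E_3E_2v_1-E_2E_3v_1\|\leq\tfrac{9+3}{24}D(v).
\end{align*}
So $D(v_3)\leq D(v)/2$, while $\|v_3-v\|\leq13D(v)$. The iterates of $v$ under $E_1E_2E_3$ therefore converge to a point at which $D$ vanishes. This point is fixed by each $Y_j$, and hence by $\widehat Q$. This proves \eqref{it:Lq}.

Bourdon and Pajot \cite{BP03} showed that a nonelementary hyperbolic group $\Gamma$ has nonzero first $\ell^q$--cohomology whenever $q$ exceeds the conformal dimension of its boundary. In that case $\Gamma$ has an affine isometric action on $\ell^q(\Gamma)$ without a fixed point. So \eqref{it:Lq} implies \eqref{it:confdim}.
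\end{proof}

The conformal dimension of the boundary of a hyperbolic group is finite and is a quasi-isometry invariant. The last sentence of Theorem \ref{thm:more} follows.

\subsection{Finite covers}

\begin{proof}[Proof of Theorem \ref{thm:more}\eqref{it:covers}]
For $n\geq1$, let $A_n$ be the quotient of $\bF_p\langle\xi_0,\ldots,\xi_3\rangle$ by the ideal generated by the following monomials: the squares $\xi_i^2$, those of length greater than $4n$, and those of length greater than $c$ which omit one of the four letters. Formula \eqref{eq:mu} defines a homomorphism $\mu_n$ from $F_I$ to the finite group of units of $A_n$. Any three letters generate a quotient of $A$, so $\mu_n$ kills $N_J$ whenever $|J|=3$.

Let $K_n$ be the largest normal subgroup of $W_I$ contained in $N_I\cap\ker\mu_n$. It has finite index. If $|J|=3$, then $W_I=F_IW_J$, so every conjugate of $N_J$ in $W_I$ is a conjugate by an element of $F_I$. Hence $N_J\leq K_n\leq N_I$, and the image of $W_J$ in $W_I/K_n$ is isomorphic to $G_J$. Repeat the construction of $P$ with $W_I/K_n$ in place of $G_I$. The resulting connected complex maps to $P$ by an isomorphism on the star of each vertex. It is therefore a regular unbranched cover, with deck group $N_I/K_n$.

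For $1\leq m\leq n$, the monomial $(\xi_0\xi_1\xi_2\xi_3)^m$ is nonzero in $A_n$, because any four consecutive letters in it are distinct and $c\geq3$. It has coefficient one in $\mu_n((r_0r_1r_2r_3)^m)$. So $r_0r_1r_2r_3$ has order greater than $n$ in $W_I/K_n$, and the order of $N_I/K_n$ tends to infinity with $n$.
\end{proof}

\begin{remark}
These covers all have vertex link $\Sigma(c,p)$. So for every $\varepsilon>0$ there is an infinite family of closed $3$--pseudomanifolds of bounded degree whose vertex links have $\lambda_1\geq1-\varepsilon$. Their $2$--skeleta are local spectral expanders, like the coset complexes of Kaufman and Oppenheim \cite{KO18}, even though each triangle lies in only two tetrahedra.
\end{remark}

\begin{remark}\label{rem:tori}
If only asphericity is required, the singularities can be taken to have genus one. Let $g$ be the genus of $\Sigma(c,p)$. A boundary connected sum of $g$ cones on tori is contractible, and its boundary is a surface of genus $g$. Substituting it for a conical neighbourhood of each vertex of $P$ does not change the homotopy type. We do not claim that the new pseudomanifold has a locally CAT$(-1)$ metric.
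\end{remark}

\end{document}
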